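# Rigid hyperholomorphic bundles over a K3 surface: an exact formula

Claude

*Autonomous unpublished manuscript*

## 0. Introduction.

A stable bundle over a K3 surface has a projectively hyperholomorphic connection ([V], Proposition 11.2). The metric and the connection come from the existence theorems of Yau and of Donaldson–Uhlenbeck–Yau, and in general neither is known explicitly. The only integrals that are readily computed from them are characteristic numbers.

This paper computes a non-topological invariant of the connection for every rigid bundle, of any rank, and every hyperkähler metric. The invariant is built from the curvature and from the Green operators of the surface and of the bundle (Definition 1.1). One of its two terms is the squared $L^2$-speed of the connection when the Kähler class moves. The answer is an elementary series over the $(-2)$-vectors of the Mukai lattice (Theorem 1.1).

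The proof has three steps. The invariant satisfies a linear Laplace equation on hyperbolic 3-spaces in the space of metrics. Its poles lie where the surface or the bundle degenerates, and wall-crossing gives the residues. A dense set of these hyperbolic spaces have compact arithmetic quotients, and on those the residues determine the solution.

The closest earlier work is in physics. String duality predicts that quartic couplings of abelian fields on K3 satisfy linear differential equations and are theta integrals ([KOP], [LSWY]). We need a geometric identity of this abelian kind, formula (5.2). We prove it on the way and claim no priority for it; the new result is the non-abelian formula.

The rigid connection of rank two was studied by Kronheimer [Kr]. Explicit descriptions of the metric near Kummer orbifolds are pursued in [KTZ] and [FXY]. Sums of positive parts which turn out to be polynomials go back to Zagier [Z]. Section 4 uses the wall analysis of Bayer and Macrì [BM], Langton's elementary modifications, and the idea behind Crawley-Boevey's lifting criterion [CB].

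The result is confined to surfaces and to rigid bundles. We do not obtain a formula for bundles with moduli, or in higher dimension.

**Contents.**

1. Rigid bundles and the main formula.
2. The family of rigid connections over the period space.
3. Laplace equations on hyperbolic 3-spaces.
4. Residues along the walls.
5. Proof of Theorem 1.1, which expresses the energy as a sum over walls.

## 1. Rigid bundles and the main formula.

Let $M$ be a K3 surface with a hyperkähler metric $g$. Its complex structures are $I_1,I_2,I_3=I_1I_2$, and its Kähler forms are $\omega_i=g(I_i\cdot,\cdot)$. We scale $g$ so that $\int\omega_i^2=1$. Note that $\omega_i^2=2\,dvol$.

Put $L=H^2(M,\mathbb Z)$ and $V=L\otimes\mathbb R$, and identify classes with harmonic forms. Fix an anti-self-dual harmonic form $a$ with $a\cdot a=-1$. For $\xi\in V$ put
$$|\xi|_+=\Big(\sum_i(\xi\cdot\omega_i)^2\Big)^{1/2},\qquad e(\xi)=\max\big(0,\ \xi\cdot a-|\xi|_+\big).$$

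Let $B$ be a Hermitian bundle of rank $r\ge2$ with a connection, and let $f$ be $\sqrt{-1}/2\pi$ times its traceless curvature. The connection is **projectively hyperholomorphic** when $f$ is anti-self-dual. It is **irreducible** when all parallel endomorphisms are scalar. Only the induced projective connection matters below.

The Mukai vector of $B$ is $v=(r,c,s)=(r,c_1,r+ch_2)$. It lies in the lattice $\mathbb Z\oplus L\oplus\mathbb Z$ with the pairing
$$\langle(r,c,s),(r',c',s')\rangle=c\cdot c'-rs'-r's .$$
An irreducible projectively hyperholomorphic bundle has $h^1(End\,B)=v^2+2$. It is **rigid** if $v^2=-2$, and in that case
$$\nu:=\int_M|f|^2=-\int_M Tr(f\wedge f)=\frac{2(r^2-1)}r .$$

**Definition 1.1.** Write $\Delta=-\nabla^*\nabla$. Define a function $u$ and a traceless Hermitian endomorphism $\varphi$ of $B$ by
$$\Delta u=|a|^2-2,\qquad\int_M u=0,\qquad\Delta\varphi=(a,f),$$
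where $(a,f)$ is the pointwise scalar product of 2-forms. The **energy** of $B$ in the direction $a$ is
$$\mathcal E=2\int_M|\nabla\varphi|^2-\int_M u\,|f|^2 .$$
We also put $D=\int_M|\nabla u|^2$.

In terms of the Green operators $G$ of $\nabla^*\nabla$,
$$\mathcal E=2\big((a,f),\,G\,(a,f)\big)_{L^2}+\big(|a|^2,\,G\,|f|^2\big)_{L^2}.$$
By Lemma 3.1 below, $2\pi\|\nabla\varphi\|$ is the speed of the connection when a Kähler class moves with velocity $a$.

For a vector $\beta=(\rho,b,s')$ of the Mukai lattice put
$$k(\beta)=-\langle\beta,v\rangle,\qquad\xi(\beta)=b-\frac\rho r\,c .$$
Expanding, and using $v^2=-2$, one finds
$$\beta^2=\xi(\beta)^2-2\,\frac\rho r\Big(k(\beta)-\frac\rho r\Big).\tag{1.1}$$

**Definition 1.2.** Let $\mathcal R=\{\gamma\in L:\gamma^2=-2\}$ be the set of **roots**. For a root $\gamma$, let $j(\gamma)\in\{0,\dots,r-1\}$ be the residue of $c\cdot\gamma$ modulo $r$. Let
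$$\mathcal S=\{\beta=(\rho,b,s'):\ \beta^2=-2,\quad0<\rho<r\,k(\beta),\quad\xi(\beta)^2<0\}.$$

**Theorem 1.1.** Let $B$ be rigid. Then $|\xi(\beta)|_+>0$ for all $\beta\in\mathcal S$, and
$$4\pi\,\mathcal E=\sum_{\gamma\in\mathcal R}\frac{j(\gamma)(r-j(\gamma))}{r}\,\frac{e(\gamma)^2}{|\gamma|_+}\;-\;\frac{2(r^2-1)}{3r}\sum_{\gamma\in\mathcal R}e(\gamma)^3\;+\;2\sum_{\beta\in\mathcal S}k(\beta)\,\frac{e(\xi(\beta))^2}{|\xi(\beta)|_+}.$$
All three series converge.

In particular the right-hand side is a quadratic form in $a$, which is not visible from its terms.

For $r=2$, formula (1.1) allows only $(\rho,k)=(1,1),(1,2),(3,2)$. Putting $\lambda=2\xi$, we obtain the following.

**Corollary 1.1.** For a rigid bundle of rank two, with congruences taken modulo $2L$,
$$4\pi\mathcal E=\frac12\sum_{\substack{\gamma^2=-2\\ \gamma\cdot c\ \rm odd}}\frac{e(\gamma)^2}{|\gamma|_+}-\sum_{\gamma^2=-2}e(\gamma)^3+\sum_{\substack{\lambda^2=-6\\ \lambda\equiv c}}\frac{e(\lambda)^2}{|\lambda|_+}+4\sum_{\substack{\lambda^2=-2\\ \lambda\equiv c}}\frac{e(\lambda)^2}{|\lambda|_+}.$$

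For the rest of the paper, $v$ is the Mukai vector of the given rigid bundle.

## 2. The family of rigid connections over the period space.

Let $Gr$ be the contractible space of positive 3-planes in $V$. We orient these planes continuously, starting from $(\omega_1,\omega_2,\omega_3)$. For $\xi^2<0$, the planes orthogonal to $\xi$ form a connected submanifold $W_\xi$ of codimension 3.

We use the Torelli theorem in the following form ([Bes], Chapter 12; [Lo]). The complement of $\bigcup_{\gamma\in\mathcal R}W_\gamma$ carries a smooth universal family $\pi$ of marked hyperkähler K3 surfaces. The fibre over $P$ has Kähler classes spanning $P$, and it has no nontrivial isometry preserving the marking.

**Definition 2.1.** The **walls** are the $W_\gamma$ for $\gamma\in\mathcal R$ and the $W_{\xi(\beta)}$ for $\beta\in\mathcal S$. Their complement is $Gr^\circ$.

For $\beta\in\mathcal S$, formula (1.1) gives $-2<\xi(\beta)^2<0$ and $\rho(rk-\rho)<r^2$. Hence only finitely many pairs $(\rho,k)$ occur, and each $\xi$ comes from boundedly many $\beta$. Since $r\xi\in L$, the walls are locally finite. Therefore $Gr^\circ$ is open and connected.

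We shall use one more consequence of (1.1):
$$\beta^2=-2,\quad\rho>0,\quad\xi(\beta)=0\quad\Longrightarrow\quad\beta=v.\tag{2.1}$$
Indeed, $\rho/r$ is then a positive rational root of $x^2-kx+1$, so $\rho=r$ and $k=2$.

**Proposition 2.1.** Every fibre over $Gr^\circ$ carries an irreducible projectively hyperholomorphic connection with Mukai vector $v$. It is unique as a projective connection. These connections form a smooth family on a $PU(r)$-bundle over the total space.

**Proof:** Take two such connections and choose unitary lifts with the same determinant. The bundle of homomorphisms between them is anti-self-dual and has Euler characteristic $-v^2=2$. Hence this bundle or its dual has a holomorphic section. The section is parallel by Bochner's formula, so it is an isomorphism, unique up to a scalar.

The linearized operator $d_A^*+d_A^+$ on traceless forms is invertible. Its kernel is $H^1(End\,B)=0$, and its cokernel consists of parallel sections. So the connection extends smoothly to all nearby metrics. By uniqueness these local families glue.

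It remains to show that existence is a closed condition in $Gr^\circ$. By Uhlenbeck's compactness theorem ([DK], Section 4.4), over a limit plane $P$ there is a projectively hyperholomorphic connection with Mukai vector $v+(0,0,l)$, where $l\ge0$. Let $\beta_i=(\rho_i,b_i,s_i)$ be the Mukai vectors of its irreducible summands. Then
$$\beta_i^2\ge-2,\qquad\xi(\beta_i)\perp P,\qquad\sum_i k(\beta_i)=2+lr .$$
If there is one summand, its square is $-2-2lr$. So $l=0$, and we are done.

Otherwise some summand has $0<\rho_i<r$ and $k(\beta_i)\ge1$. By (1.1) its square is negative, hence equal to $-2$. By (2.1), $\xi(\beta_i)\neq0$. Thus $\beta_i\in\mathcal S$ and $P$ lies on a wall, which is a contradiction. $\blacksquare$

So $D$ and $\mathcal E$ are smooth functions of the pair $(P,a)$, where $P\in Gr^\circ$, $a\perp P$ and $a^2=-1$. The underlying projective bundle depends only on $r$, $c\bmod r$ and $v^2$. Hence both functions are invariant under the isometries of $L$ which preserve the orientation of positive planes and are trivial modulo $r$.

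## 3. Laplace equations on hyperbolic 3-spaces.

For a function $h$, or a section $h$ of $End\,B$, put $d_ih=-(\nabla h)\circ I_i$. For a function this is the contraction of its gradient with $\omega_i$. For $y=\sum y_i\omega_i$, a computation in a quaternionic frame gives
$$d_1h\wedge d_2h\wedge y=y_3|\nabla h|^2dvol,\qquad dd_ih\wedge\omega_l=\delta_{il}\,\Delta h\;dvol,\qquad d^*d_ih=0.\tag{3.1}$$
For Hermitian sections, $d$ is the covariant differential and one takes the trace in the first identity. The curvature terms in the other two identities vanish because $f\wedge\omega_i=0$.

**Lemma 3.1.** Fix $i$, and keep $I_i$ and the two other Kähler forms fixed. For small $s$, let $\omega(s)$ be the Ricci-flat form in the class $\cosh s\,[\omega_i]+\sinh s\,[a]$. Then $a(s)=\omega'(s)$ is harmonic and anti-self-dual, and
$$a'(0)=\omega_i+dd_iu .$$
In Coulomb gauge the rigid connections $A(s)$ satisfy
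$$\frac{\sqrt{-1}}{2\pi}A'(0)=d_i\varphi .$$
Their $I_i$-holomorphic structures are all isomorphic.

**Proof:** The form $\omega(s)^2$ does not depend on $s$. So $a(s)$ is a closed primitive $(1,1)$-form, and therefore harmonic and anti-self-dual.

The form $a'(0)-\omega_i$ is exact and of type $(1,1)$. Differentiating $a\wedge\omega=0$ gives $a'(0)\wedge\omega_i=|a|^2dvol$. The $dd^c$-lemma and (3.1) now give the first formula.

The form $b=\frac{\sqrt{-1}}{2\pi}A'(0)$ satisfies
$$d^*b=0,\qquad db\wedge\omega_l=-\delta_{il}\,f\wedge a=\delta_{il}\,(a,f)\,dvol.$$
By (3.1), $d_i\varphi$ is a solution, and by rigidity it is the only one. It is an infinitesimal complex gauge transformation for $I_i$, which gives the last claim. $\blacksquare$

We call such a path of metrics a **Kähler segment**.

Every tangent vector to $Gr^\circ$ has a unique lift to the total space along which the derivatives of the Kähler forms are harmonic. The lift exists by Lemma 3.1, since tangents to Kähler segments span the tangent space. It is unique because a vector field preserving all the $\omega_i$ is zero. We call these lifts **horizontal**.

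Extend the fibrewise connections to a connection on the total space, requiring Coulomb gauge in the horizontal directions. Let $\hat f$ be its curvature, normalized in the same way as $f$.

For $\alpha\in V$ there is a unique 2-form $\hat\alpha$ on the total space with the following properties:

- its restriction to each fibre is the harmonic form of class $\alpha$;
- its contraction with a horizontal lift is coclosed on the fibres;
- its value on two horizontal lifts has mean zero on the fibres;
- $d\hat\alpha=\pi^*\chi(\alpha)$ for some 3-form $\chi(\alpha)$ on the base.

To construct it locally, take any closed extension of the harmonic forms. Add the differential of a 1-form vanishing on vertical vectors to get the second property. Then add a 2-form from the base to get the third. Uniqueness follows from $H^1(M)=0$.

Integration along the fibres gives two 2-forms on $Gr^\circ$:
$$\eta(\alpha)=\pi_*\big(Tr\,\hat f^2\wedge\hat\alpha\big),\qquad\eta_0(\alpha)=\pi_*\big(\hat\alpha^3\big).$$
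With $q(\alpha)=\alpha\cdot\alpha$, they satisfy
$$d\eta=-\nu\,\chi,\qquad d\eta_0=3q\,\chi.\tag{3.2}$$

**Definition 3.1.** Let $U\subset V$ be a subspace of signature $(3,1)$. A **leaf** $H$ is one sheet of the hyperboloid $\{a\in U:a^2=-1\}$, embedded in $Gr$ by $a\mapsto P=a^\perp\cap U$.

A leaf is a hyperbolic space of curvature $-1$, oriented by $T_aH=P$. Its geodesic segments in $Gr^\circ$ are Kähler segments. Every pair $(P,a)$ lies on the leaf with $U=P\oplus\mathbb Ra$.

Write $\alpha\in U$ as $ta+y$ with $y\in P$. Then $t$ is a function on $H$, $y$ is a vector field on $H$, and
$$\nabla t=-y,\qquad\operatorname{div}y=-3t,\qquad q(\alpha)=|y|^2-t^2.\tag{3.3}$$
We identify vector fields on $H$ with 2-forms by contraction with the volume form.

**Proposition 3.1.** On $H\cap Gr^\circ$, for $\alpha\in U$, we have
$$\eta_0(\alpha)=-3t^2(3Dy+t\nabla D),\qquad\eta(\alpha)=-(\mathcal Ey+t\nabla\mathcal E),$$
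$$\Delta_HD=15D,\qquad\Delta_H\mathcal E=3\mathcal E+6\nu D .$$

**Proof:** Let $X_1,X_2,X_3$ be the horizontal lifts of an oriented orthonormal frame $\omega_1,\omega_2,\omega_3$ of $TH$. By Lemma 3.1, the derivative along $X_i$ of the harmonic form of class $\alpha$ is $t\,dd_iu$. Therefore, on the fibres,
$$\iota_{X_i}\hat\alpha=t\,d_iu,\qquad\iota_{X_i}\hat f=d_i\varphi .$$

Since $d\hat\alpha$ comes from the base, Cartan's formula gives, on the fibres,
$$d\big(\hat\alpha(X_1,X_2)\big)=\iota_{[X_1,X_2]}\hat\alpha-\mathcal L_{X_1}\iota_{X_2}\hat\alpha+\mathcal L_{X_2}\iota_{X_1}\hat\alpha .$$
At a given point of $H$, apply this to the constant class $\alpha=[\omega_l]$. At this point $t=0$ and $X_it=-\delta_{il}$. Let $\Omega$ be the vertical part of $[X_1,X_2]$, and put $g_l=\hat\alpha(X_1,X_2)$. We obtain
$$\nabla g_l=I_l\Omega+\delta_{1l}I_2\nabla u-\delta_{2l}I_1\nabla u,\qquad l=1,2,3.$$

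This system has the solution $\Omega=I_3\nabla u$, $g_1=g_2=0$, $g_3=-u$. It has no other solution with the $g_l$ of mean zero, because the difference of two fields $\Omega$ would preserve all the $\omega_l$. Thus
$$\hat\alpha(X_1,X_2)=-y_3u+t\,h_3,$$
where the function $h_3$ has mean zero and does not depend on $\alpha$.

Pointwise we have $\alpha^2=(2|y|^2-t^2|a|^2)\,dvol$. Also $\int u|a|^2=-D$. Using (3.1), we get
$$\eta_0(\alpha)(X_1,X_2)=3\int_M\Big(\hat\alpha(X_1,X_2)\,\alpha^2-2t^2\,d_1u\wedge d_2u\wedge\alpha\Big)=-9t^2y_3D+t^3(\cdots),$$
where the dots do not depend on $\alpha$.

The form $\eta$ is linear in $\alpha$. For $t=0$ we have $f\wedge\alpha=0$ and $\iota_{X_i}\hat\alpha=0$ on the fibre. In that case
$$\eta(\alpha)(X_1,X_2)=\int_M\Big(-y_3u\,Tr f^2-2\,Tr(d_1\varphi\wedge d_2\varphi)\wedge y\Big)=-y_3\mathcal E .$$

Permuting the indices cyclically, we find vector fields $Z_0$ and $Z$ on $H$, independent of $\alpha$, such that
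$$\eta_0(\alpha)=3t^2(-3Dy+tZ_0),\qquad\eta(\alpha)=-\mathcal Ey+tZ .$$
By (3.3), their divergences are
$$3t\big(-3t\,y\cdot(\nabla D+Z_0)+t^2(9D+\operatorname{div}Z_0)+6|y|^2D\big)$$
and
$$-y\cdot(\nabla\mathcal E+Z)+t(3\mathcal E+\operatorname{div}Z).$$

By (3.2), the first expression is divisible by $|y|^2-t^2$ as a polynomial in $\alpha$. This forces $Z_0=-\nabla D$ and $\Delta_HD=15D$. It also shows that $\chi(\alpha)=6tD\,vol_H$.

By (3.2) again, the second expression equals $-6\nu tD$. This gives $Z=-\nabla\mathcal E$ and the equation for $\mathcal E$. $\blacksquare$

## 4. Residues along the walls.

By (3.2), the pair $(\eta,\eta_0)$ is a closed 2-form on $Gr^\circ$ with values in
$$Q=\big(V^*\oplus S^3V^*\big)\big/\{(-\nu\ell,\,3q\ell):\ \ell\in V^*\}.$$
We identify $V^*$ with $V$.

Let $W_\gamma$ be a wall, where $\gamma\in L$ is primitive but not necessarily a root. Coorient it by the functions $\gamma\cdot\omega_1,\ \gamma\cdot\omega_2,\ \gamma\cdot\omega_3$. The **residue** along $W_\gamma$ is the period of $(\eta,\eta_0)$ over a small linking sphere, taken at a point lying on no other wall. Such points form a connected set, so the residue does not depend on the point.

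Put $\delta_\gamma=1$ if $\gamma$ is a root, and $\delta_\gamma=0$ otherwise.

**Proposition 4.1.** The residue along $W_\gamma$ is the class of $(N_\gamma,\ \delta_\gamma\gamma^3)$, where $\gamma^3$ denotes the cubic form $\alpha\mapsto(\gamma\cdot\alpha)^3$ and
$$N_\gamma=\delta_\gamma\,\frac{j(\gamma)(r-j(\gamma))}r\,\gamma\;+\;2\sum_{\beta\in\mathcal S,\ \xi(\beta)\in\mathbb R_{>0}\gamma}k(\beta)\,\xi(\beta).$$

The proof takes up the rest of this section. We first turn the residue into intersection numbers.

Tensoring by a smooth line bundle, we may assume that $c^2>0$ and $0\le c\cdot\gamma<r$. Choose a holomorphic disc of periods $\sigma(z)\perp c$ with $\gamma\cdot\sigma(z)=z$, such that $\sigma(0)$ is very general in $\langle c,\gamma\rangle^\perp$.

Choose a positively oriented rational vector $\kappa_0\in\langle c,\gamma\rangle$ orthogonal to $\gamma$, with $\kappa_0^2>2$. Put $\kappa_t=\kappa_0-t\gamma$. For small $\tau$, the planes
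$$\langle\kappa_t,\ \operatorname{Re}\sigma(z),\ \operatorname{Im}\sigma(z)\rangle,\qquad|t|\le\tau,\quad|z|\ll\tau,$$
form a ball which meets the walls only at its centre. Its boundary is a linking sphere.

Over the discs $t=\pm\tau$ we have holomorphic families $\mathcal X^\pm$ of surfaces. They carry holomorphic bundles $\mathcal B^\pm$, which are the unique deformations of the stable rigid bundles on the central fibres. For $z\neq0$ the two families, with their projectivized bundles, are identified along Kähler segments, by Lemma 3.1. So the total space over the sphere is
$$Y=\mathcal X^+\cup(-\mathcal X^-).$$

The central fibre $X$ of $\mathcal X^+$ is projective, with $NS(X)_{\mathbb Q}=\langle c,\gamma\rangle$. If $\gamma$ is not a root, then $\mathcal X^-=\mathcal X^+$.

If $\gamma$ is a root, it is the class of a smooth rational curve $C\subset X$. Its normal bundle in $\mathcal X^+$ is $\mathcal O(-1)^2$, and $\mathcal X^-$ is the flop of $\mathcal X^+$ along $C$. The central fibre of $\mathcal X^-$ is again $X$, with the marking reflected in $\gamma$ ([BR]).

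Extend $\alpha\in V$ to $\tilde\alpha\in H^2(Y)$, using the identification of $\mathcal X^+$ and $\mathcal X^-$ outside the flopped curves. The residue is represented by
$$\Big(\int_Y\big(2ch_2-c_1^2/r\big)\,\tilde\alpha,\ \ \int_Y\tilde\alpha^3\Big),\tag{4.1}$$
because another choice of the extension changes (4.1) by an element $(-\nu\ell,3q\ell)$. The usual formula for triple intersections under a flop gives
$$\int_Y\tilde\alpha^3=\delta_\gamma\,(\gamma\cdot\alpha)^3.\tag{4.2}$$

To compute the first entry of (4.1), we connect $\mathcal B^+$ with $\mathcal B^-$ by elementary modifications. We use Bridgeland stability conditions on $X$, and the following facts about them.

**(a)** ([Br], Theorem 1.1 and Proposition 9.3.) The distinguished component of the space of stability conditions covers a connected domain of central charges $Z$. This domain consists of charges which define a suitably oriented positive plane and vanish on no algebraic $(-2)$-vector. The walls for a fixed Mukai vector are locally finite.

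**(b)** ([Br]; [Hu], Theorem 0.2.) For $\kappa$ ample with $\kappa^2>2$, the charge $\langle\exp(\theta+\sqrt{-1}\kappa),\cdot\rangle$ defines a geometric stability condition. Every $\kappa$-stable bundle of slope $\theta\cdot\kappa$ is stable for it.

**(c)** ([Br], Theorem 12.1 and the proof of Proposition 13.2.) Suppose a path leaves the geometric chamber through a general point of the face $\kappa\cdot C=0$, $0<\theta\cdot C<1$. Then the spherical twist by $\mathcal O_C(-1)$ carries the continuation of the path into the geometric chamber.

**(d)** ([BM], Theorem 2.15; [HMS], Proposition 2.9.) For a generic stability condition, each algebraic $(-2)$-vector is the class of a stable object. The stable factors of a semistable object $E$ with $Ext^1(E,E)=0$ are spherical.

Call an algebraic $(-2)$-vector $\beta\ne v$ **active** for $Z$ if $Z(\beta)/Z(v)$ is real and lies in the interval $(0,k(\beta))$. Its **partner** $k(\beta)v-\beta$ is a $(-2)$-vector with the same $k$ and the opposite $\xi$. The partner of an active vector is active.

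**Lemma 4.1.** Consider a generic path of stability conditions, and a perfect complex $\mathcal F$ on $\mathcal X^+$. Suppose that the derived restriction $E=\mathcal F|_X$ is stable of class $v$ just before some moment. Then $E$ ceases to be stable at this moment if and only if there are active vectors.

In that case there is a perfect complex $\mathcal F'$, equal to $\mathcal F$ outside $X$, whose restriction to $X$ is stable of class $v$ just after this moment. The classes $2ch_2-c_1^2/r$ of $\mathcal F$ and $\mathcal F'$ differ by the push-forward from $X$ of
$$2\sum k(\beta)\,\xi(\beta).$$
The sum is over the active $\beta$ for which $\operatorname{Im}\big(Z(\beta)/Z(v)\big)$ passes from positive to negative values.

**Proof:** Consider the lattice of algebraic vectors whose charge at this moment is a real multiple of $Z(v)$. Since the path is generic, it has rank at most two. Call a vector in it positive if the multiple is positive.

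Distinct stable objects of the same phase have non-negative Mukai pairing. Among three positive vectors in a plane, one is a non-negative combination of the other two. Hence there are at most two stable spherical objects of the phase of $E$. By (d), every positive $(-2)$-vector is a non-negative integral combination of their classes.

Suppose that $E$ remains stable. Then $v$ is one of these classes. So $kv$ cannot be a sum of two positive $(-2)$-vectors different from $v$, and nothing is active.

Suppose now that $E$ does not remain stable. Then there are exactly two such objects $S$ and $T$, and
$$v=n_S[S]+n_T[T],\qquad n_S,n_T>0.$$
Let $S$ be the one of larger phase before the crossing, and put $m=\dim Ext^1(S,T)$.

Extensions of $S^{n_S}$ by $T^{n_T}$ correspond to representations of the Kronecker quiver with $m$ arrows. Since $v^2=-2$, the dimension vector $(n_S,n_T)$ is a real root. So there is a unique indecomposable representation, and it is stable. A stable object of class $v$ and given phase is unique, because $\chi(v,v)=2$. Therefore there is a triangle
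$$T^{n_T}\to E\to S^{n_S}.$$

Let $\mathcal F'$ be the fibre of $\mathcal F\to i_*S^{n_S}$, where $i$ is the inclusion of $X$. The normal bundle of $X$ is trivial, so the restriction $E'=\mathcal F'|_X$ fits in a triangle
$$S^{n_S}\to E'\to T^{n_T}.$$

We show that $E'$ is indecomposable. Since $E'$ extends to $\mathcal X^+$, the product of its Atiyah class with the Kodaira–Spencer class is zero. The same then holds for any direct summand. Taking traces, we see that the first Chern class of a summand is orthogonal to $\sigma'(0)$, so it is proportional to $c$.

We apply the lemma only when $\xi([S])$ is a nonzero multiple of $\gamma$ (this is checked below), and we assume this from now on. The class of a summand is then proportional to the primitive vector $v$. So $E'$ is indecomposable, and hence stable after the crossing.

Since $ch(\mathcal F)-ch(\mathcal F')=n_S\,i_*ch(S)$, the classes $2ch_2-c_1^2/r$ differ by $2n_S\,i_*\xi([S])$. It remains to express this through the active vectors.

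Define $w_0=0$, $w_1=1$ and $w_{l+1}=mw_l-w_{l-1}$. The positive real roots are the vectors
$$\beta_l=w_l[S]+w_{l-1}[T],$$
together with those obtained by exchanging $S$ and $T$. For $m=1$ one takes $l\le2$.

Suppose that $v=\beta_n$. The active vectors are the positive roots other than $v$ which become negative under the reflection in $v$. These are $\beta_1,\dots,\beta_{n-1}$, which lie on the side of $S$, and their partners. The recursion gives
$$k(\beta_l)=w_{n-l+1}-w_{n-l-1},\qquad\beta_l\equiv\frac{w_{n-l}}{w_{n-1}}[S]\pmod{\mathbb Qv}.$$
The sum telescopes:
$$\sum_{l<n}k(\beta_l)\,\xi(\beta_l)=w_n\,\xi([S])=n_S\,\xi([S]).$$

If $v$ belongs to the other series, the same computation gives $n_T\,\xi([T])$ for the side of $T$. Passing to partners gives $-n_T\,\xi([T])=n_S\,\xi([S])$ for the side of $S$. $\blacksquare$

The description of the active vectors in this proof did not use the assumption on $\xi([S])$. It shows that $\xi([S])$ is a nonzero multiple of $\xi(\beta)$ for any active $\beta$. So the assumption holds as soon as some active $\beta$ has $\xi(\beta)\in\mathbb R\gamma$.

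**Proof of Proposition 4.1:** Fix a rational $\varepsilon$ with $0<\varepsilon<1/2r$, and put
$$\theta_t=\frac cr-\varepsilon\Big(\gamma-\frac{\gamma\cdot\kappa_t}{\kappa_t^2}\,\kappa_t\Big),\qquad Z_t=\big\langle\exp(\theta_t+\sqrt{-1}\kappa_t),\ \cdot\ \big\rangle .$$
For an algebraic $(-2)$-vector $\beta=(\rho,b,s')$ we have $\operatorname{Im}Z_t(\beta)=\kappa_t\cdot\xi(\beta)$. Suppose that this vanishes.

If $\rho\neq0$, the Hodge index theorem gives
$$2\rho\,Z_t(\beta)=\rho^2\kappa_t^2-2-(b-\rho\theta_t)^2>0.$$
If $\rho=0$, then $t=0$, the vector $b=\pm\gamma$ is a root, and
$$Z_0(\beta)=-k(\beta)/r\pm2\varepsilon .$$
This number is nonzero, and it is negative when $k(\beta)>0$.

So $Z_t$ vanishes on no algebraic $(-2)$-vector, and $Z_t(v)>0$. Apply the two formulas to $\beta$ and to its partner. We see that $\beta\ne v$ is active for $Z_t$ exactly when
$$\kappa_t\cdot\xi(\beta)=0\qquad\text{and}\qquad0<\rho<r\,k(\beta).$$
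By (2.1) and the Hodge index theorem, such a $\beta$ lies in $\mathcal S$. Our ball meets the walls only at its centre. Hence active vectors occur only at $t=0$, and they are exactly the $\beta\in\mathcal S$ with $\xi(\beta)\in\mathbb R\gamma$.

By (a), the path $Z_t$, with $t$ running from $\tau$ to $-\tau$, lifts to a path of stability conditions starting at the geometric one. Perturb it slightly to a generic path with the same endpoints.

By local finiteness, only finitely many vectors are active on paths near the given one. The ratio $Z(\beta)/Z(v)$ is never $0$ or $k(\beta)$, so being active is a closed condition. Therefore no new active vectors appear, and the assumption made in Lemma 4.1 holds at every crossing.

For the same reason, the signed number of times that $Z(\beta)/Z(v)$ crosses the interval $(0,k(\beta))$ does not change under the perturbation. An upward crossing of $\beta$ is a downward crossing of its partner, which has the opposite $\xi$.

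By (b), we may start with $\mathcal F=\mathcal B^+$ and apply Lemma 4.1 at each crossing. We obtain a perfect complex $\mathcal F$, equal to $\mathcal B^+$ outside $X$, whose restriction to $X$ is stable at the end of the path. The modifications contribute
$$2\sum_{\beta\in\mathcal S,\ \xi(\beta)\in\mathbb R_{>0}\gamma}k(\beta)\;\xi(\beta)\cdot\alpha$$
to the first entry of (4.1).

If $\gamma$ is not a root, then $\mathcal F|_X=\mathcal B^-|_X$ by (b). So $\mathcal F=\mathcal B^-$, and we are done.

Now let $\gamma$ be a root. Let $p_\pm:\mathcal Y\to\mathcal X^\pm$ be the common blow-up, with exceptional divisor $R=C\times C$. Put
$$\Phi(\mathcal F)=Rp_{-*}\big(p_+^*\mathcal F\otimes\mathcal O(R)\big).$$
On the central fibre, the kernel of $\Phi$ is the nonsplit extension of $\mathcal O_{C\times C}(-1,-1)$ by the structure sheaf of the diagonal. This is the kernel of the twist by $\mathcal O_C(-1)$.

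Write $j=j(\gamma)=c\cdot\gamma$. We have $\theta_0\cdot C=j/r+2\varepsilon\in(0,1)$. So (b) and (c) give $\Phi(\mathcal F)=\mathcal B^-$.

The complexes $\mathcal F$ and $\Phi(\mathcal F)$ agree outside the flopped curves, so together they define a class in $K^0(Y)$. By Riemann–Roch for $p_-$, the number $\int_Ych_2\,\tilde\alpha$ equals $\gamma\cdot\alpha$ times a universal linear function of the rank and of the degree on $C$.

To determine this function, note that $\Phi$ takes line bundles of degree $0$ or $1$ on $C$ to their strict transforms. By (4.2), the function is therefore one half of the degree. Also by (4.2), $\int_Yc_1^2\,\tilde\alpha=j^2\,\gamma\cdot\alpha$. So the flop contributes $(j-j^2/r)\,\gamma\cdot\alpha$, which is the remaining term of $N_\gamma$. $\blacksquare$

## 5. Proof of Theorem 1.1, which expresses the energy as a sum over walls.

Let $H$ be a leaf which meets $Gr^\circ$, and let $\xi_U$ denote the projection of $\xi$ to $U$. The wall $W_\xi$ meets $H$ if and only if $\xi_U^2<0$. The intersection is then transversal, and it consists of the single point $p\in H$ proportional to $\xi_U$. We call these points **poles**. They form a discrete subset of $H$.

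Put $\mathcal E'=\mathcal E-\frac\nu2D$. By Proposition 3.1, away from the poles we have
$$\Delta_HD=15D,\qquad\Delta_H\mathcal E'=3\mathcal E'.$$
The decaying radial solution of $\Delta_HF=(n^2-1)F$ is
$$G_n(d)=\frac{\exp(-nd)}{\sinh d},$$
where $d$ is the distance from the centre.

**Lemma 5.1.** Near a pole $p$, the functions $D-m_pG_4$ and $\mathcal E'-(m'_p-\frac\nu2m_p)G_2$ extend smoothly across $p$, where
$$m_p=\frac1{12\pi}\sum_\gamma\delta_\gamma\,(\gamma\cdot p)^3,\qquad m_p'=\frac1{4\pi}\sum_\gamma N_\gamma\cdot p .$$
The sums are over the primitive $\gamma$ such that $W_\gamma$ is a wall through $p$ and $\gamma\cdot p>0$.

**Proof:** We first bound the diameters of the metrics near $p$, by a standard argument (compare [T]).

Each such metric is joined by a Kähler segment to a metric on a fixed small sphere around $p$. The two Kähler forms $\omega$ and $\omega_0$ have the same volume form. A function $h$ which is 1-Lipschitz for $\omega$ therefore satisfies
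$$\int|dh|^2_{\omega_0}\le C\,[\omega]\cdot[\omega_0].$$
By the Poincaré inequality for $\omega_0$, the variance of $h$ is bounded. Take for $h$ the distance from one end of a diameter of $\omega$. By the Bishop–Gromov inequality, its variance is at least a fixed multiple of the squared diameter. So the diameters are bounded.

For a Ricci-flat metric, the Green function is bounded below by $-C\,\mathrm{diam}^2/\mathrm{Vol}$ ([BaM], Theorem 3.2). Since $\Delta u\ge-2$, it follows that $u\le C$. Hence $\mathcal E\ge-C$ near $p$.

By Bôcher's theorem, a non-negative solution of $\Delta_HF=(n^2-1)F$ in a punctured ball is a multiple of $G_n$ plus a smooth solution. Apply this first to $D$, and then to $\mathcal E'+CG_2$ with $C$ large. We obtain the assertion of the lemma with some constants $m_p$ and $m_p'$.

It remains to find these constants. By Proposition 3.1, for $\alpha\in U$ the periods of $(\eta,\eta_0)$ over spheres shrinking to $p$ tend to
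$$\big(4\pi m'_p\,t,\ \ 12\pi m_p\,t^3\big),\qquad t=-\alpha\cdot p .$$
Now move the ball bounded by such a sphere into general position. This shows that the sphere is homologous in $Gr^\circ$ to the sum of the linking spheres of the walls through $p$. Their orientations are the positive ones when $\gamma\cdot p>0$.

For these $\gamma$ we have $\gamma\cdot\alpha=t\,(\gamma\cdot p)$. Compare the limit above with Proposition 4.1. The ambiguity $(-\nu\ell,3q\ell)$ vanishes on $U$, because $t^3$ is not divisible by $q|_U$. This gives the stated values. $\blacksquare$

**Proposition 5.1.** Suppose that $U$ is rational and anisotropic over $\mathbb Q$. Then the formula of Theorem 1.1 holds on $H\cap Gr^\circ$.

**Proof:** A subgroup of finite index in $O(U\cap L)$ preserves $H$ with its orientation, and extends by the identity on $U^\perp$ to isometries of $L$ which are trivial modulo $r$. This subgroup preserves $D$ and $\mathcal E$. It acts on $H$ cocompactly, because $U$ is anisotropic.

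Hence $m_p$ and $m_p'$ are bounded, and the number of poles within distance $d$ of a given point is $O(\exp 2d)$. So the series
$$\sum_pm_p\,G_4\big(d(a,p)\big),\qquad\sum_p\Big(m_p'-\frac\nu2m_p\Big)G_2\big(d(a,p)\big)$$
converge. By Lemma 5.1, they differ from $D$ and $\mathcal E'$ by smooth invariant eigenfunctions of $\Delta_H$ with positive eigenvalues. These differences vanish by the maximum principle.

Let $\xi\cdot a>|\xi|_+$, and let $p$ be the point of $H$ proportional to $\xi_U$. With $d=d(a,p)$ we have
$$\xi\cdot a=(\xi\cdot p)\cosh d,\qquad|\xi|_+=(\xi\cdot p)\sinh d.$$
Therefore
$$(\xi\cdot p)\,G_2=\frac{e(\xi)^2}{|\xi|_+},\qquad(\xi\cdot p)^3\,G_4=\frac{e(\xi)^4}{|\xi|_+},\qquad(\xi\cdot p)^3\,(G_4-G_2)=-2\,e(\xi)^3.\tag{5.1}$$
In particular,
$$D=\frac1{12\pi}\sum_{\gamma\in\mathcal R}\frac{e(\gamma)^4}{|\gamma|_+}.\tag{5.2}$$
Finally,
$$\mathcal E=\sum_pm_p'\,G_2+\frac\nu2\sum_pm_p\,(G_4-G_2).$$
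Substituting (5.1) and the value of $N_\gamma$ gives the formula of Theorem 1.1. $\blacksquare$

To pass to arbitrary leaves, we need the series to converge uniformly.

**Lemma 5.2.** Fix $n\in(0,2]$, and let $(P,a)$ run over a compact set, with $P\in Gr$. Consider the vectors $\xi\in\frac1rL$ with $\xi^2=-n$ and $e(\xi)>0$. They satisfy $e(\xi)\le1/|\xi|_+$. The number of them with $|\xi|_+\le R$ is $O(R^{8/3})$, uniformly in $(P,a)$.

**Proof:** Put $U=P\oplus\mathbb Ra$, and use the Euclidean norm $\|\xi\|^2=2|\xi|_+^2-\xi^2$. Write $\xi=\xi_U+\xi'$. The condition $e(\xi)>0$ gives
$$-2\le\xi_U^2<0,\qquad\|\xi'\|^2<2.$$
Since $e(\xi)=-\xi_U^2/(\xi\cdot a+|\xi|_+)$, the first claim follows.

The points $\xi_U$ lie within a bounded distance of the 3-dimensional light cone of $U$. At the cost of a constant factor, we may pass to a subset in which they are at least $1$ apart. Put $h=R^{1/9}$.

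The number of points which have no other point within distance $h$ is $O(R^3/h^3)$.

For each of the remaining points there is a vector $\zeta\in\frac1rL$ such that
$$(\xi+\zeta)^2=\xi^2,\qquad1\le\|\zeta_U\|\le h,\qquad\|\zeta'\|\le3.$$
There are $O(h^4)$ possibilities for $\zeta$. For a fixed $\zeta$, the equation $2\,\xi\cdot\zeta=-\zeta^2$ confines $\xi_U$ to a slab of width $O(h^2)$ around a linear hyperplane of $U$.

The area of a zone on the 2-sphere is proportional to its height. So the slab meets our neighbourhood of the cone in a set of volume $O(h^2R^2)$. The total count is therefore
$$O\big(R^3/h^3+h^6R^2\big)=O(R^{8/3}).\qquad\blacksquare$$

**Proof of Theorem 1.1:** By Lemma 5.2, the terms of the three series are $O(|\xi|_+^{-3})$, and their tails converge uniformly on compact sets of pairs $(P,a)$. So both sides of the formula are continuous for $P\in Gr^\circ$.

The lattice $L$ contains four orthogonal vectors with squares $2,2,2,-14$. They span an anisotropic rational subspace, because $7$ is not a sum of three rational squares. The group $SO(V_{\mathbb Q})$ is dense in $SO(V)$. Hence the anisotropic rational subspaces are dense among all subspaces of signature $(3,1)$. By Proposition 5.1 and continuity, the formula holds for all $P\in Gr^\circ$ and all $a$.

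It remains to check that the plane $P$ of the given metric lies in $Gr^\circ$. It lies on no wall of a root. Suppose that $P\in W_{\xi(\beta)}$ for some $\beta\in\mathcal S$, and choose $a$ with $\xi(\beta)\cdot a>0$.

The given connection extends smoothly to nearby metrics, as in the proof of Proposition 2.1. So $\mathcal E$ is bounded near $(P,a)$. On the right-hand side of the formula, the cubic series is also bounded there, and all the other terms are non-negative. But the term of $\beta$ tends to infinity as we approach $(P,a)$ from $Gr^\circ$. This contradiction proves Theorem 1.1. $\blacksquare$
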